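\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Cm}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\x}{\mathrm{x}}
\newcommand{\y}{\mathrm{y}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}

\title{The geodesic X-ray transform with an attenuation of finite degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study geodesic X-ray transforms on simple surfaces whose attenuation is a polynomial in the velocity with smooth matrix coefficients. Injectivity is known in degree at most one, and Monard and Paternain suggested that it might persist in every finite degree. We prove that it does for scalar attenuations. For matrix attenuations it persists up to degree three and no further: there is a counterexample of degree four on the Euclidean disk. There is also a counterexample, of higher degree, with $2\times 2$ matrices.
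\end{abstract}

\section{Introduction}

The subject of this paper is the injectivity of attenuated X-ray transforms on surfaces, when the attenuation depends polynomially on the direction of the ray.

Let $(M,g)$ be a compact oriented Riemannian surface with smooth boundary, with unit tangent bundle $SM$, geodesic flow $\varphi_s$ and geodesic vector field $X$. Write $\partial_+(SM)$ and $\partial_-(SM)$ for the inward and outward pointing unit vectors over $\partial M$, and $\tau(\x,v)$ for the exit time. We assume throughout that $(M,g)$ is {\it simple}: the boundary is strictly convex, $\tau$ is finite, and there are no conjugate points.

An {\it attenuation of rank $n$} is a function $\A\in C^\infty(SM,\Cm^{n\times n})$. It determines a weight $W$ through $XW=W\A$, $W|_{\partial_+(SM)}=\mathrm{id}$, and hence a transform
\[
I_{\A,0}f(\x,v):=\int_0^{\tau(\x,v)}(Wf)(\varphi_s(\x,v))\,ds,\qquad f\in C^\infty(M,\Cm^n),\quad (\x,v)\in\partial_+(SM).
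\]
We say that $\A$ has {\it degree at most $N$} if it restricts to a trigonometric polynomial of degree at most $N$ on every circle $S_\x M$. An attenuation of degree zero is a Higgs field, and one of degree at most one is the sum of a Higgs field and a connection.

Injectivity in degree at most one is by now understood. In the Euclidean plane, the scalar transform of SPECT was inverted in \cite{ABK,No1}, and matrix attenuations were treated in \cite{E}. On simple surfaces, scalar Higgs fields were dealt with in \cite{SU}, and unitary connections with skew-Hermitian Higgs fields in \cite{PSU12}. Without unitarity, Monard and Paternain \cite{MP} obtained Fredholm inversion formulas and several injectivity results for connections. Generic injectivity is proved in \cite{Z}, and injectivity in negative curvature in \cite{PS1}. Paternain and Salo \cite{PS2} then proved that $I_{\A,0}$ is injective for every $\A$ of degree at most one on every simple surface.

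Some restriction on $\A$ is necessary, since Boman \cite{Bo} constructed a smooth positive weight on the Euclidean disk whose transform has a kernel. Real analytic and generic scalar weights do give injective transforms \cite{BQ,FSU}. So do all invertible weights in dimension at least three, in the presence of a strictly convex function \cite{PSUZ}. In the introduction of \cite{MP} it is suggested that, on surfaces, finiteness of the degree could be enough to exclude Boman's phenomenon.

\medskip
\noindent{\bf Question:} Is $I_{\A,0}$ injective on a simple surface whenever $\A$ has finite degree?
\medskip

To our knowledge the answer was not known in any degree $N\ge2$, even for $n=1$ and $g$ Euclidean. (The planar weights studied in \cite{No2} form a different class: there it is $W$, and not $W^{-1}XW$, that has finite degree.) It turns out that the answer depends on both the rank and the degree.

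\section{Main results}

In rank one the answer is affirmative.

\begin{theorem}\label{thm:scalar}
Let $(M,g)$ be a simple surface and let $\A\in C^\infty(SM,\Cm)$ have finite degree. Then $I_{\A,0}$ is injective on $C^\infty(M)$.
\end{theorem}

The same then holds for triangular matrices, by treating one component at a time. For general matrices we prove the following.

\begin{theorem}\label{thm:three}
Let $(M,g)$ be a simple surface and let $\A\in C^\infty(SM,\Cm^{n\times n})$ have degree at most three. Then $I_{\A,0}$ is injective on $C^\infty(M,\Cm^n)$.
\end{theorem}

Neither the rank in Theorem \ref{thm:scalar} nor the degree in Theorem \ref{thm:three} can be increased.

\begin{theorem}\label{thm:counter}
Let $M$ be a Euclidean disk. In each of the following cases there are a smooth attenuation $\A$ and a smooth $f\ne0$, both supported over a compact subset of the interior of $M$, such that $I_{\A,0}f=0$:
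\begin{itemize}
\item[$(i)$] $\A$ has rank two and degree at most fifteen;
\item[$(ii)$] $\A$ has degree four and sufficiently large rank.
\end{itemize}
\end{theorem}

The same threshold governs a non-linear problem. Let $U_\A$ solve $(X+\A)U_\A=0$ with $U_\A|_{\partial_+(SM)}=\mathrm{id}$, and let $C_\A:=U_\A|_{\partial_-(SM)}$ be the scattering data.

\begin{corollary}\label{cor:nonlinear}
If $(M,g)$ is simple and $\A$ has degree at most three, then $C_{\A+\Phi}$ determines the Higgs field $\Phi\in C^\infty(M,\Cm^{n\times n})$. This fails for some $\A$ of degree four on the Euclidean disk.
\end{corollary}

We do not determine the least rank in Theorem \ref{thm:counter}$(ii)$, and our counterexamples are not skew-Hermitian.

The positive results begin with a regularity statement. If $I_{\A,0}f=0$, then the solution of the transport equation extends holomorphically to the whole complexification $\Cm\setminus\{0\}$ of each circle $S_\x M$. The proof uses the matrix holomorphic integrating factors of Bohr and Paternain \cite{BP}. Complex velocities go back to \cite{ABK,No1} in the plane, and analyticity in the velocity appears in \cite{PS1} as a hypothesis under which a Carleman estimate can be applied.

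At a complex velocity of size $R$, the transport equation becomes a Beltrami equation with a potential of size $R^{N-1}$. A Carleman weight of size $\sigma$ absorbs this potential if $R^{N-1}\lesssim\sigma^{1/2}$, and it controls $f$ if $R^2\gtrsim\sigma^{1/2}$. The two requirements are compatible precisely when $N\le3$. A scalar potential need not be absorbed, because it commutes with its adjoint, and it even improves the estimate where it is large. The difficulty then lies at the zeros of the coefficients of $\A$. We deal with them by letting $R$ depend on the point and by adding convexity to the weight near the zeros. The idea of adapting a Carleman weight to the equation or to the solution is familiar from \cite{W,KT}, and our localization scale is in the spirit of \cite{BF}.

The counterexamples come from elliptic equations without unique continuation, which we build by the method of Pli\'s \cite{Pl}; see also \cite{H}. The new point is that such equations can be encoded in transport equations of small rank or of small degree.

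\medskip
\noindent{\bf Outline.} Section \ref{sec:prelim} collects known facts and two elementary tools. The extension to complex velocities is carried out in Section \ref{sec:complex}. Theorems \ref{thm:scalar} and \ref{thm:three} are proved in Section \ref{sec:inj}, and Theorem \ref{thm:counter} and Corollary \ref{cor:nonlinear} in Section \ref{sec:counter}. Two technical lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setting and notation}

\noindent{\bf Coordinates and Fourier modes.} Global isothermal coordinates $\x=(x_1,x_2)$ identify $M$ with the closed unit disk and $g$ with $e^{2\lambda}|dz|^2$, where $z=x_1+ix_2$. Let $\theta$ be the angle between $v$ and $\partial_{x_1}$. Put $t=e^{i\theta}$, $V=\partial_\theta$, $\partial=\partial_z$ and $\dbar=\partial_{\bar z}$. Then
\begin{equation}\label{eq:X}
X=e^{-\lambda}\big(t\partial+t^{-1}\dbar+(t^{-1}\dbar\lambda-t\,\partial\lambda)\,t\partial_t\big).
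\end{equation}
We expand functions on $SM$ as $u=\sum_k u_k(\x)t^k$ and set $\Pi_ju:=\sum_{k\ge j}u_kt^k$. Norms without a subscript are $L^2$ norms, for the Liouville measure on $SM$ and the Lebesgue measure on $M$. The operators $\nabla$, $\Delta$ and the disks $B(\x,r)$ are Euclidean.

\medskip
\noindent{\bf Transport equations.} We use three known facts about simple surfaces.
\begin{itemize}
\item[(F1)] $I_{\A,0}f=0$ if and only if there is $u\in C^\infty(SM,\Cm^n)$ with
\begin{equation}\label{eq:transport}
(X+\A)u=-f,\qquad u|_{\partial(SM)}=0.
\end{equation}
The smoothness of $u$ is \cite[Proposition 5.2]{PSU12}.
\item[(F2)] If $\B$ is an attenuation with $\B_k=0$ for $k>1$, then there is $G\in C^\infty(SM,GL(n,\Cm))$ such that $(X+\B)G=0$ and neither $G$ nor $G^{-1}$ has positive modes. This is the complex conjugate of \cite[Theorem 1.3]{BP}.
\item[(F3)] There is a real $r\in C^\infty(SM)$ such that $\|VXw\|^2-\|Xw\|^2=\|(X-r)Vw\|^2$ for all smooth $w$ vanishing on $\partial(SM)$. This is the Pestov identity, written with a solution of the Riccati equation $Xr+r^2+\kappa=0$, where $\kappa$ is the Gaussian curvature; see \cite[Chapter 4]{PSUbook}.
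\end{itemize}

\begin{lemma}\label{lem:pestov}
For $\B$ as in {\rm(F2)} there is $C$ such that $\|V\Pi_1w\|\le C\|V\Pi_2(X+\B)w\|$ for all $w\in C^\infty(SM,\Cm^n)$ vanishing on $\partial(SM)$.
\end{lemma}

\begin{proof}
Let first $\B=0$. Since $\Pi_2Xw=\Pi_2X\Pi_1w$, we may assume $w=\Pi_1w$. Then $Xw$ has no negative modes, so (F3) gives $\|(X-r)Vw\|\le\|V\Pi_2Xw\|$. Integration along geodesics and Santal\'o's formula give $\|Vw\|\le C\|(X-r)Vw\|$.

In general write $w=G\tilde w$, with $G$ from (F2). Then
\[
\Pi_1w=\Pi_1(G\,\Pi_1\tilde w),\qquad \Pi_2X\tilde w=\Pi_2\big(G^{-1}\Pi_2(X+\B)w\big).
\]
Multiplication by a smooth matrix is bounded for the norm $\|\cdot\|+\|V\cdot\|$, which is equivalent to $\|V\cdot\|$ on the range of $\Pi_1$. The first case, applied to $\tilde w$, finishes the proof.
\end{proof}

\subsection{Holomorphic least squares problems}

The following lemma is a form of the curvature formula for a holomorphic quotient bundle.

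\begin{lemma}\label{lem:ls}
Let $\Hs_1,\Hs_2$ be Hilbert spaces. Let the bounded operators $P(s):\Hs_1\to\Hs_2$ and the vectors $F(s)\in\Hs_2$ depend holomorphically on $s$ in a connected open subset of $\Cm$, with each $P(s)$ bounded below. Let $w(s)$ minimize $\|F(s)-P(s)w\|$, and let $d(s)$ be the minimum.
\begin{itemize}
\item[$(i)$] If $\|P'(s)h\|\le K\|P(s)h\|$ for all $s$ and $h$, then $\|P\partial_{\bar s}w\|\le Kd$, and $\log d+K^2(\re s)^2$ is subharmonic or identically $-\infty$.
\item[$(ii)$] If $d$ vanishes on a non-empty open set, then $d\equiv0$ and $w$ is holomorphic.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $w=(P^*P)^{-1}P^*F$, $e:=F-Pw$ and $d^2=\|e\|^2$ are real analytic, and $\partial_{\bar s}e=-P\partial_{\bar s}w$. Differentiating $P^*e=0$ in $\bar s$ gives $P^*P\partial_{\bar s}w=(P')^*e$. Pairing with $\partial_{\bar s}w$ we find $\|\partial_{\bar s}e\|=\|P\partial_{\bar s}w\|\le Kd$. From the identity $\langle\partial_{\bar s}e,e\rangle=0$ and its $s$-derivative we obtain
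\[
\partial_sd^2=\langle\partial_se,e\rangle,\qquad \partial_s\partial_{\bar s}d^2=\|\partial_se\|^2-\|\partial_{\bar s}e\|^2 .
\]
By Cauchy--Schwarz, $\partial_s\partial_{\bar s}\log d^2\ge-K^2$ wherever $d>0$. This proves $(i)$. In $(ii)$, analyticity gives $d\equiv0$, and then $\partial_{\bar s}w=0$ because the hypothesis of $(i)$ always holds locally.
\end{proof}

\subsection{A Carleman estimate for Beltrami operators}

Let $\Omega\subset\Cm$ be bounded and open. Let $\mu,b$ be complex {\it scalar} functions and $\phi$ a real function, all smooth on $\overline\Omega$, with $|\mu|+|\nabla\mu|\le\delta\le\frac12$. Put $p:=b-\partial\phi-\mu\dbar\phi$ and
\begin{equation}\label{eq:PQ}
P:=e^\phi(\partial+\mu\dbar+b)e^{-\phi}=\partial+\mu\dbar+p,\qquad Q:=\dbar+\bar\mu\partial-\bar p.
\end{equation}
Solving for $\partial w$ and $\dbar w$ gives the pointwise bound
\begin{equation}\label{eq:grad}
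|\nabla w|\le C\big(|Pw|+|Qw|+|p||w|\big).
\end{equation}

\begin{lemma}\label{lem:carleman}
There is an absolute constant $C_0$ with the following property. If
\[
\Delta\phi\ge C_0\big(\delta|\nabla\phi|+\delta|\nabla^2\phi|+|b|+|\nabla b|\big)\quad\text{in }\Omega,
\]
then $\|Qw\|^2+\frac14\int_\Omega\Delta\phi\,|w|^2\le2\|Pw\|^2$ for all $w\in H^1_0(\Omega,\Cm^n)$.
\end{lemma}

\begin{proof}
Since $p$ is scalar, $|pw|=|\bar pw|$, and expanding the squares gives
\[
|Pw|^2-|Qw|^2=(1-|\mu|^2)\big(|\partial w|^2-|\dbar w|^2\big)+2\re\big(\bar p\,(\partial+\mu\dbar)|w|^2\big).
\]
Multiply by $\varrho:=(1-|\mu|^2)^{-1}\in[1,2]$ and integrate. As $\|\partial w\|=\|\dbar w\|$, we get
\[
\int\varrho\big(|Pw|^2-|Qw|^2\big)=\int-2\re\big(\partial(\varrho\bar p)+\dbar(\varrho\mu\bar p)\big)|w|^2 .
\]
The coefficient of $|w|^2$ is $\frac12\Delta\phi+O(\delta|\nabla\phi|+\delta|\nabla^2\phi|+|b|+|\nabla b|)$.
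\end{proof}

\section{Complex velocities}\label{sec:complex}

In this section and the next, $\A$ has degree at most $N$, where $N\ge2$, and $u,f$ are smooth and satisfy \eqref{eq:transport}. The complex conjugate triple $(\bar\A,\bar u,\bar f)$ satisfies the same assumptions.

\subsection{Holomorphic extension in the fibres}

Apply (F2) to the scalar attenuation $t^{-1}Xt$, which has degree at most one by \eqref{eq:X}. With the resulting $G$, put $\zeta:=tG$. Then $X\zeta=0$, and $\zeta^{-1}$ has only negative modes.

\begin{proposition}\label{prop:entire}
The series $\sum_ku_k(\x)t^k$ converges in $C^\infty(M)$, locally uniformly for $t\in\Cm\setminus\{0\}$.
\end{proposition}

\begin{proof}
The attenuation $\B:=\zeta^{1-N}\A$ has no modes above $1$. Hence the functions $w^j:=\Pi_1(\zeta^{-j(N-1)}u)$, $j\ge0$, satisfy
\begin{equation}\label{eq:rec}
\Pi_2(Xw^{j+1}+\B w^j)=\Pi_2\big(\zeta^{-(j+1)(N-1)}(X+\A)u\big)=-\Pi_2\big(\zeta^{-(j+1)(N-1)}f\big)=0 .
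\end{equation}
Let $\Hs_2$ be the completion of the smooth functions in the range of $\Pi_2$ for the norm $\|V\cdot\|$. Let $\Hs_1$ be the completion of the smooth functions in the range of $\Pi_1$ that vanish on $\partial(SM)$, for the norm $\|V\Pi_2X\cdot\|$. Put $P(s):=\Pi_2(X+s\B)$.

Lemma \ref{lem:pestov} with zero attenuation gives $\|\Pi_2\B w\|_{\Hs_2}\le C\|Vw\|\le C\|w\|_{\Hs_1}$, so $P(s):\Hs_1\to\Hs_2$ is bounded. The same lemma with attenuation $s\B$ gives
\[
\|w\|_{\Hs_1}\le\|P(s)w\|_{\Hs_2}+C|s|\|Vw\|\le C_s\|P(s)w\|_{\Hs_2}\qquad\text{for every }s\in\Cm .
\]
By \eqref{eq:rec}, $\|w^{j+1}\|_{\Hs_1}\le C\|w^j\|_{\Hs_1}$. Thus $w(s):=\sum_js^jw^j$ converges for small $s$, and it solves $P(s)w(s)=P(0)w^0$. By Lemma \ref{lem:ls}$(ii)$ it extends to an entire function, so $\|w^j\|^{1/j}\to0$.

For $k=j(N-1)$ we have $\Pi_1(t^{-k}u)=\Pi_1(G^kw^j)$, so that $\|\Pi_{k+1}u\|\le\|G\|_\infty^k\|w^j\|$. It follows that $\|u_k\|^{1/k}\to0$ as $k\to+\infty$. Since the $u_k$ are bounded in every Sobolev space on $M$, interpolation gives the same decay in every $C^l(M)$ norm. For the negative modes, use the conjugate triple.
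\end{proof}

\subsection{Reduction to a family of Beltrami equations}

The function $G$ extends holomorphically and without zeros to $1<|t|\le\infty$. With $X$ given by \eqref{eq:X}, the equations $X\zeta=0$ and \eqref{eq:transport} remain true for $|t|>1$, by comparison of Laurent coefficients. By the inverse function theorem at $t=\infty$, there is $R_*$ such that $t\mapsto\zeta(\x,t)$ has an inverse $t=T(\x,\zeta)$ for $|\zeta|\ge R_*$. The quotient $T/\zeta$ is smooth and nowhere zero on $M\times\{R_*\le|\zeta|\le\infty\}$, and it is holomorphic in $\zeta$.

From now on $\zeta$ is an independent variable. Because $X$ annihilates $\zeta(\x,t)$, the chain rule shows that $U(\x,\zeta):=u(\x,T(\x,\zeta))$ solves, for each fixed $\zeta$,
\begin{equation}\label{eq:beltrami}
(\partial+\mu\dbar+b)U=\gamma f\quad\text{in }M,\qquad U|_{\partial M}=0,
\end{equation}
where
\[
\mu:=T^{-2},\qquad \gamma:=-e^\lambda T^{-1},\qquad b:=\sum_{|j|\le N}b_jT^{j-1},\qquad b_j:=e^\lambda\A_j .
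\]
In particular $|\mu|+|\nabla\mu|\le C|\zeta|^{-2}$ and $|\gamma|\le C|\zeta|^{-1}$.

Next we express $f$ in terms of $U$. The zeroth mode of \eqref{eq:transport} reads $f=f_++f_-$, where
\[
f_+:=-e^{-\lambda}(\dbar+\dbar\lambda)u_1-\tfrac12\A_0u_0-\sum_{k=1}^N\A_{-k}u_k
\]
and $\overline{f_-}$ is the same expression for the conjugate triple. Cauchy's formula gives $2\pi i\,u_k=\oint UT^{-k-1}\partial_\zeta T\,d\zeta$. Hence, for all $R\ge R_*$,
\begin{equation}\label{eq:contour}
f_+=\oint_{|\zeta|=R}\big(\alpha\,\dbar U+\beta U\big)\frac{d\zeta}{\zeta},\qquad |\alpha|\le C|\zeta|^{-1},\quad|\beta|\le C,
\end{equation}
with coefficients $\alpha(\x,\zeta)$ and $\beta(\x,\zeta)$ that are holomorphic in $\zeta$.

\section{Injectivity}\label{sec:inj}

\subsection{Attenuations of degree three -- proof of Theorem \ref{thm:three}}

Let $N=3$ and suppose $f\ne0$. There is $C_1\ge1$ such that $|b|\le C_1|\zeta|^2$. Let $x_*$ be the maximum of $x_1$ on the support of $f$. Given $\Lambda\ge1$, choose $h\in C^\infty([-1,1])$ and a small neighbourhood $J$ of $x_*$ in $[-1,1]$ such that
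\[
h''\ge32C_1^2,\qquad 1\le h'\le64C_1^2+2,\qquad h''\ge\Lambda^2\ \text{ on }J .
\]
Put $S:=\{\x\in M:x_1\in J\}$ and $\phi:=R^4h(x_1)$. The constants $C$ below are independent of $\Lambda$ and $R$.

For $|\zeta|=R$, define $P,Q$ by \eqref{eq:PQ} with zero potential. Since $\delta=O(R^{-2})$, Lemma \ref{lem:carleman} applies once $R$ is large in terms of $h$. By \eqref{eq:beltrami}, the function $w:=e^\phi U$ satisfies $Pw=\gamma e^\phi f-bw$. Therefore
\[
\|Qw\|^2+\frac{R^4}4\int h''|w|^2\le2\|Pw\|^2\le4C_1^2R^4\|w\|^2+CR^{-2}\|e^\phi f\|^2 .
\]
The term $4C_1^2R^4\|w\|^2$ is absorbed by half of the integral on the left. We obtain
\[
\|Pw\|+\|Qw\|+R^2\Lambda\|w\|_{L^2(S)}\le CR^{-1}\|e^\phi f\| .
\]
By \eqref{eq:grad} and the bound on $h'$, we have $e^\phi|\alpha\dbar U+\beta U|\le CR^{-1}(|Pw|+|Qw|+R^4|w|)$. Inserting this in \eqref{eq:contour} gives
\[
\|e^\phi f_+\|_{L^2(S)}\le C(R^{-2}+\Lambda^{-1})\|e^\phi f\| .
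\]
We may take $C_1$ to be valid for the conjugate triple as well. The same bound then holds for $f_-$, and hence for $f$. On the other hand, $\|e^\phi f\|_{L^2(S)}/\|e^\phi f\|\to1$ as $R\to\infty$, because $h$ is strictly increasing. Thus $1\le C/\Lambda$ for every $\Lambda$, a contradiction. \qed

\subsection{Scalar attenuations -- proof of Theorem \ref{thm:scalar}}

Let $n=1$, fix $\varepsilon:=1/(8N)$, and let $\sigma$ be a large parameter. Constants $c,C>0$ are independent of $\sigma$. A quantity is {\it negligible} if it is $O(\sigma^{-k})$ for every $k$.

Extend the $b_j$ to functions in $C_c^\infty(\Cm)$. We call a disk $B$ of radius $r\le1$ {\it regular} if
\[
2r\sup_B|\nabla b_j|\le\inf_B|b_j|+\sigma^{-N}\qquad\text{for all }|j|\le N .
\]
Let $\ell_0(\x)$ be the largest radius of a regular disk centred at $\x$, and put $\ell:=\max(\ell_0,\sigma^{-1})$. A disk contained in a regular disk is regular, so $\ell$ is $1$-Lipschitz. The following lemma is proved in Appendix \ref{app:weight}.

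\begin{lemma}\label{lem:weight}
For large $\sigma$ there is a real $\phi\in C^\infty(M)$ such that
\[
\Delta\phi\ge\sigma^{1+\varepsilon}/\ell,\qquad|\nabla\phi|+\ell\,|\nabla^2\phi|\le\sigma^{1+3\varepsilon}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:scalar}]
Suppose $f\ne0$, and add a constant to $\phi$ so that $\|e^\phi f\|=1$. Put $R_0:=\sigma^{2\varepsilon}$. For $|\zeta|\ge R_0$ we may take $\delta=C\sigma^{-4\varepsilon}$ in Lemma \ref{lem:carleman}, and then $\delta(|\nabla\phi|+|\nabla^2\phi|)\le C\sigma/\ell$. For $|\zeta|=R_0$ we also have $|b|+|\nabla b|\le\sigma$. Lemma \ref{lem:carleman} and \eqref{eq:beltrami} therefore give
\begin{equation}\label{eq:apriori}
\|e^\phi U(\cdot,\zeta)\|\le1,\qquad|\zeta|=R_0 .
\end{equation}

\noindent{\bf Step 1: localization.} Cover $M$ by $O(\sigma^4)$ disks of radius $\sigma^{-2}$ centred in $M$. On one of them, with centre $\x_0$, the norm of $e^\phi f$ is at least $c\sigma^{-2}$. Put
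\[
l:=\ell(\x_0),\qquad H:=\sigma^{1+\varepsilon}/l,\qquad\Omega:=B(\x_0,l/2)\cap M^{\rm int},\qquad\psi:=\phi-\tfrac H{12}|\x-\x_0|^2 .
\]
On $\Omega$ we have $l/2\le\ell\le3l/2$. Hence $\Delta\psi\ge H/3$ and $|\nabla\psi|+l|\nabla^2\psi|\le C\sigma^{1+3\varepsilon}$ there. Take $\chi\in C_c^\infty(B(\x_0,l/2))$ with $0\le\chi\le1$, $\chi=1$ on $B(\x_0,l/4)$ and $|\nabla\chi|\le C\sigma$. The function $F:=\chi e^\psi f$ satisfies
\begin{equation}\label{eq:F}
c\sigma^{-2}\le\|F\|\le1 .
\end{equation}
We will prove that
\begin{equation}\label{eq:goal}
\|\chi e^\psi f_+\|\le C\sigma^{-\varepsilon}\|F\| .
\end{equation}
The conjugate triple has the same regular disks, so the same $\chi$ and $\psi$ serve for it, and \eqref{eq:goal} also holds for $f_-$. Adding the two bounds contradicts \eqref{eq:F} when $\sigma$ is large.

Let $P_\zeta,Q_\zeta$ be the operators \eqref{eq:PQ} on $\Omega$, formed with the weight $\psi$ and the coefficients $\mu,b$ of \eqref{eq:beltrami}. Put $w^0(\zeta):=\chi e^\psi U(\cdot,\zeta)\in H^1_0(\Omega)$. On the support of $\nabla\chi$ we have $\psi\le\phi-Hl^2/192$, and $Hl^2\ge\sigma^\varepsilon$. So \eqref{eq:apriori} gives
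\begin{equation}\label{eq:inner}
\big\||\nabla\chi|e^\psi U\big\|+\|P_\zeta w^0-\gamma F\|\le e^{-Hl^2/200},\qquad|\zeta|=R_0 .
\end{equation}

\noindent{\bf Step 2: choice of a larger circle.} Let $m(r):=\sum_{j=2}^N|b_j(\x_0)|r^{j-1}$, and note that $m(\sigma^{4\varepsilon})\le C\sigma^{1/2}$. If $l=\sigma^{-1}$, put $R:=\sigma^{4\varepsilon}$. Otherwise $B(\x_0,l)$ is regular, and we let $R$ be the largest number in $[\sigma^{4\varepsilon},\sigma]$ with $m(R)\le\sigma$. In both cases
\[
|b|+|\zeta\partial_\zeta b|+l|\nabla b|\le C\sigma\qquad\text{on }\Omega\times\{R_0\le|\zeta|\le8R\}.
\]
Since $\sigma/l=\sigma^{-\varepsilon}H$, Lemma \ref{lem:carleman} applies for all these $\zeta$. Together with \eqref{eq:grad} it gives, for $w\in H^1_0(\Omega)$,
\begin{equation}\label{eq:local}
\|Q_\zeta w\|+H^{1/2}\|w\|\le C\|P_\zeta w\|,\qquad\|\nabla w\|\le C\big(\|P_\zeta w\|+\sigma^{1+3\varepsilon}\|w\|\big).
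\end{equation}
In particular $\|w\|_{H^1}$ and $\|P_\zeta w\|$ agree up to a factor $\sigma^2$. Moreover $\zeta\partial_\zeta P_\zeta=(\zeta\partial_\zeta\mu)(\dbar-\dbar\psi)+\zeta\partial_\zeta b$, so
\[
\|(\zeta\partial_\zeta P_\zeta)w\|\le C\big(\|P_\zeta w\|+\sigma\|w\|\big)\le K\|P_\zeta w\|,\qquad K^2:=C\sigma l .
\]

\noindent{\bf Step 3: continuation of the approximate solution.} Let $\tilde w(\zeta)$ minimize $\|\gamma F-P_\zeta w\|$ over $H^1_0(\Omega)$, and let $d(\zeta)$ be the minimum. By Lemma \ref{lem:ls}$(i)$ with $s=\log\zeta$, the function $\log d+K^2\log^2|\zeta|$ is subharmonic. On $|\zeta|=R_0$ we have $d\le e^{-Hl^2/200}$ by \eqref{eq:inner}, and on $|\zeta|=8R$ we have $d\le\|\gamma F\|\le1$. For $R_0\le|\zeta|\le4R$ the maximum principle gives
\[
\log d\le K^2\log^2(8R)-\frac{Hl^2}{200}\,\frac{\log2}{\log(8R/R_0)}\le\sigma l\Big(C\log^2\sigma-\frac{c\,\sigma^\varepsilon}{\log\sigma}\Big).
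\]
As $\sigma l\ge1$, $d$ is negligible on this annulus. By Lemma \ref{lem:ls}$(i)$ so is $\|\partial_{\bar\zeta}\tilde w\|_{H^1}$, and by \eqref{eq:inner} so is $\|\tilde w-w^0\|_{H^1}$ on the inner circle.

Subtract from $\tilde w$ the Cauchy transform of $\partial_{\bar\zeta}\tilde w$ over the annulus, which is again negligible. The result is a function $w(\zeta)\in H^1_0(\Omega)$, continuous on $R_0\le|\zeta|\le4R$ and holomorphic inside, such that $\|w-w^0\|_{H^1}$ is negligible for $|\zeta|=R_0$. In view of \eqref{eq:F}, it satisfies
\begin{equation}\label{eq:Pw}
\|P_\zeta w(\zeta)\|\le C|\zeta|^{-1}\|F\| .
\end{equation}

\noindent{\bf Step 4: an improved bound on $|\zeta|=R$.} We claim that
\begin{equation}\label{eq:gain}
\|w(\zeta)\|\le C\sigma^{-1}\|F\|,\qquad|\zeta|=R .
\end{equation}
If $l=\sigma^{-1}$, then $H^{1/2}\ge\sigma$. In this case, and also when $R=\sigma$, the claim follows from \eqref{eq:local} and \eqref{eq:Pw}. In the remaining case $m(R)=\sigma$, and regularity of $B(\x_0,l)$ gives
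\begin{equation}\label{eq:large}
\sum_{j=2}^N|b_j(\x)|R^{j-1}\ge\sigma/2,\qquad\x\in\Omega .
\end{equation}

We use the following fact. If $h=\sum_{i=-N-1}^{N-1}\bar t^{\,i}h_i(t)$ with each $h_i$ holomorphic in $\frac13<|t|<3$, then
\begin{equation}\label{eq:poly}
\max_i\sup_{1/2\le|t|\le2}|h_i|\le C_N\|h\|_{L^2(1/3<|t|<3)} .
\end{equation}
Indeed, $\bar t^{N+1}h$ is annihilated by the elliptic operator $\partial_{\bar t}^{2N+1}$, so all its derivatives obey such a bound. The $h_i$ are recovered from its $\bar t$-derivatives by solving a triangular system.

For almost every $\x\in\Omega$, the Laurent series in $\zeta$ of $w$ and $\nabla w$ converge at $\x$ to holomorphic functions on the open annulus. We have
\[
Q_\zeta w=(\dbar w+w\,\dbar\psi)+\bar T^{-2}(\partial w+w\,\partial\psi)-\sum_{|j|\le N}\bar T^{j-1}\,\bar b_jw .
\]
Let $T_\infty(\x)$ be the value of $T/\zeta$ at infinity, and use the variable $t:=T/(RT_\infty)=\zeta/R+O(R^{-1})$. In this variable $Q_\zeta w$ has the form required for \eqref{eq:poly}, with $h_{j-1}=-(R\bar T_\infty)^{j-1}\bar b_jw$ for $j\ge2$. By \eqref{eq:large} and \eqref{eq:poly},
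\[
\sigma^2\sup_{|\zeta|=R}|w(\x,\zeta)|^2\le CR^{-2}\int_{R/4<|\zeta|<4R}|Q_\zeta w(\x,\zeta)|^2\,d^2\zeta .
\]
Integrating in $\x$ and using \eqref{eq:local} and \eqref{eq:Pw} proves \eqref{eq:gain}.

\medskip
\noindent{\bf Step 5: conclusion.} Multiply \eqref{eq:contour}, taken on the circle $|\zeta|=R_0$, by $\chi e^\psi$. By \eqref{eq:inner} and Step 3, the function $\chi e^\psi f_+$ differs negligibly in $L^2$ from
\[
\oint_{|\zeta|=R_0}\big(\alpha(\dbar w-w\,\dbar\psi)+\beta w\big)\frac{d\zeta}\zeta .
\]
The integrand is holomorphic, so we may move the contour to $|\zeta|=R$. By \eqref{eq:local}, \eqref{eq:Pw} and \eqref{eq:gain}, the norm of the integral is then at most
\[
C\big(R^{-2}+R^{-1}\sigma^{3\varepsilon}+\sigma^{-1}\big)\|F\|\le C\sigma^{-\varepsilon}\|F\| .
\]
Negligible errors are absorbed by means of \eqref{eq:F}. This proves \eqref{eq:goal}, and with it the theorem.
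\end{proof}

\section{Counterexamples}\label{sec:counter}

In this section the metric is Euclidean, so that $X=t\partial+t^{-1}\dbar$.

\subsection{Two elliptic equations with compactly supported solutions}

\begin{proposition}\label{prop:plis}
There are smooth coefficients on $\Cm$ for which the following equations have smooth solutions supported in $|z|\le1$:
\begin{itemize}
\item[$(i)$] $\partial w_l+\dbar w_{l+1}=c_lw_0$ for $0\le l\le6$, with $w_7=0$ and $w_0\not\equiv0$;
\item[$(ii)$] $\partial^{56}w=\sum_{j=0}^{55}c_j'\,\partial^jw+\sum_{j=1}^{30}c_j''\,\dbar^jw$, with $w\not\equiv0$.
\end{itemize}
\end{proposition}

Near the unit circle write $z=e^{-y+i\vartheta}$, and put
\[
D:=\partial_y+i\partial_\vartheta=-2z\partial,\qquad\bar D:=\partial_y-i\partial_\vartheta=-2\bar z\dbar .
\]
The operator we use for $(ii)$ is a version of one in \cite{Pl}. Since we need compact support and also a system, we include a proof of the following gluing lemma in Appendix \ref{app:glue}. Components of vectors are numbered from $0$.

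\begin{lemma}\label{lem:glue}
Let $L$ be a square system of order $m$ in $(\partial_y,\partial_\vartheta)$ whose coefficients are polynomials in $y$, the coefficient of $\partial_y^m$ being constant and invertible. Let $a\ge2$ be an integer, and let $\nu(h),\rho(h)$ be real Laurent polynomials, both asymptotic to $\frac12h^{-2a}$ as $h\to0$. Put $s:=(y-h)/h^a$. Suppose that there are a real function $S(s)$ and a real vector $\beta(s,h)$, smooth near the origin, with $S''(0)=-2a$ and $\beta_0(0,0)>0$, such that
\[
E^{-1}L(E\beta)=O(h^\infty),\qquad E:=\exp\big(i\nu\vartheta+\rho y+S(s)/h\big),
\]
together with all $s$-derivatives. Then there are $y_*>0$ and smooth vectors $Y,k$ on $(-\infty,y_*)\times S^1$, vanishing for $y\le0$, such that $LY=Y_0k$. Near $y=y_*$, the component $Y_0$ has no zeros and has positive winding number in $\vartheta$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:plis}]
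Put $\xi:=h\partial_s$. We recall the WKB construction at a simple root. Consider a formal series $\sum_{k\ge0}h^kp_k(s,\xi)$, where the $p_k$ are real polynomials with $p_0(0,0)=0\ne\partial_\xi p_0(0,0)$. Let $S$ solve $p_0(s,S')=0$ with $S'(0)=0$. Then the series annihilates $e^{S/h}$ times a real formal power series in $h$ with positive leading coefficient. The coefficients are found successively, on a fixed interval, from non-singular linear first order equations. Borel's lemma turns them into a smooth amplitude with error $O(h^\infty)$.

\medskip
\noindent{\bf Proof of $(i)$.} With $Y_7=0$, consider the system
\[
(LY)_l:=(D+2l)Y_l-(\bar D-2l-2)Y_{l+1}-q_lY_0,\qquad0\le l\le6,
\]
where $q_0=\dots=q_4=0$, $q_5=7$ and $q_6=-6y$. Take $a=3$, $2\nu=h^{-6}-h^{-5}$ and $2\rho=h^{-6}+h^{-5}$. After conjugation by $e^{i\nu\vartheta+\rho y}$,
\[
D=h^{-5}(1+h\xi),\qquad\bar D=h^{-6}(1+h^2\xi),\qquad y=h(1+h^2s).
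\]
The operators $D+2l$ and $\bar D-2l-2$ are invertible as formal series in $h$. The equations with $l\le4$ and $l=6$ therefore express $Y_1,\dots,Y_6$ as formal power series of operators applied to $Y_0$. The equation with $l=5$ then says that $Y_0$ is annihilated by
\[
(1+h\xi)^6(1+h^2\xi)^{-5}+6(1+h^2\xi)(1+h\xi)^{-1}(1+h^2s)-7+O(h^5)=h^2\big(21\xi^2+\xi+6s+O(h)\big).
\]
Thus $S''(0)=-6=-2a$, and Lemma \ref{lem:glue} applies. The functions $w_l:=(-\bar z/z)^lY_l$ satisfy
\[
-2z(\partial w_l+\dbar w_{l+1})=(-\bar z/z)^l(k_l+q_l)w_0 ,
\]
which is the required system in $|z|>e^{-y_*}$.

It remains to fill in the inner disk, after slightly decreasing $y_*$. Choose distinct points $z_i$ in its interior, as many as the winding number of $w_0$. Near the edge of this disk, $w_0/\prod_i(z-z_i)$ has a smooth logarithm. Extending the logarithm suitably, we extend $w_0$ so that it vanishes in the inner disk only at the $z_i$, and equals $z-z_i$ near $z_i$. Extend the other functions so that $w_1=-\bar z$ and $w_2=\dots=w_6=0$ near each $z_i$. Then $\partial w_l+\dbar w_{l+1}$ vanishes near the $z_i$, and dividing it by $w_0$ extends $c_l$ smoothly.

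\medskip
\noindent{\bf Proof of $(ii)$.} Take $L:=D^{56}+\bar D^{29}-y^{112}\bar D^{30}$, $a=56$ and $\nu=\rho=\frac12h^{-112}$. After the same conjugation,
\[
D=h^{-57}\xi,\qquad\bar D=h^{-112}(1+h^{55}\xi),\qquad1-y^{112}\bar D=-h^{55}\big(\xi+112s+O(h^{55})\big).
\]
Since $29\cdot112-55=3193$ and $56\cdot57=3192$, we get $-h^{3193}L=\xi+112s+O(h)$. Thus $S''(0)=-2a$, and Lemma \ref{lem:glue} applies. After division by $(2z)^{56}$, the equation $Lw=kw$ for $w:=Y$ has the required form in $|z|>e^{-y_*}$.

Extend $w$ to the inner disk as we extended $w_0$. Extend all coefficients except $c_0'$ so that they vanish near the $z_i$. Since $\partial^{56}w=0$ near the $z_i$, the equation determines a smooth extension of $c_0'$.
\end{proof}

\subsection{Lowering the degree to four}

Let $\Rr:=\Cm[\partial,\dbar,t,t^{-1}]$ and $\Rr_0:=\Cm[\partial,\dbar]$. The ring $\Rr$ is commutative and contains $X$. Elements of $\Rr_0$ will contribute to the source $f$. Define subspaces of $\Rr$ by
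\[
\F_0:=\Rr_0+\Cm\,t^2\partial^{56},\qquad\F_{k+1}:=\Rr_0+\mathrm{span}\{t^ie:\ 0\le i\le4,\ e\in\Rr,\ Xe\in\F_k\}.
\]

\begin{lemma}\label{lem:algebra}
We have $t^2\partial^j\in\F_{56-j}$ for $0\le j\le55$, and $t^2\dbar^j\in\F_{56-j}$ for $1\le j\le30$.
\end{lemma}

\begin{proof}
In the field of fractions of $\Rr$ put $\omega:=-t^2\partial/\dbar$, so that $X=t^{-1}\dbar(1-\omega)$. For $k\ge0$, $d\ge1$ and $k+d\le57$, let
\[
S_{k,d}:=\{p\in\Cm[\omega]:\ \deg p\le d,\ \ \partial^{56-k-d}\dbar^d\,p(\omega)\in\F_k\}.
\]
Then $\omega\in S_{0,1}$, and $1\in S_{k,d}$ if $k+d\le56$. The lemma asserts that $\omega\in S_{56-j,1}$ and $\omega\in S_{56-j,j+1}$ for the stated values of $j$. The following rules hold whenever the indices in the conclusion add up to at most $57$:
\begin{align}
(1-\omega)p\in S_{k,d}\ &\Longrightarrow\ \omega p\in S_{k+1,d},\quad\omega^2p\in S_{k+1,d+1},\label{eq:r1}\\
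(1-\omega)^2p\in S_{k,d}\ &\Longrightarrow\ \omega^5p\in S_{k+2,d+3}.\label{eq:r2}
\end{align}
For \eqref{eq:r1}, the element $e:=t\,\partial^{56-k-d}\dbar^{d-1}p$ of $\Rr$ satisfies $Xe\in\F_k$, so $te,t^3e\in\F_{k+1}$. For \eqref{eq:r2}, the element $e:=t^6\partial^{56-k-d}\dbar^{d-2}p$ of $\Rr$ satisfies $X(t^{-4}Xe)\in\F_k$. Hence $Xe\in\F_{k+1}$ and $t^4e\in\F_{k+2}$. This is the only place where degree four is needed.

Define
\[
\mathsf Bp:=\omega\,\frac{p(\omega)-p(1)}{\omega-1},\qquad\mathsf Ap:=\omega\,\mathsf Bp .
\]
By \eqref{eq:r1}, $\mathsf B$ maps $S_{k,d}$ to $S_{k+1,d}$ and $\mathsf A$ maps it to $S_{k+1,d+1}$. Call a polynomial {\it positive} if it is non-constant and has non-negative coefficients. The operator $\mathsf A$ sends a positive polynomial to a positive polynomial of degree one higher. A direct computation gives $(\mathsf{BA}-\mathsf{AB})p=p'(1)\,\omega$. Therefore
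\begin{equation}\label{eq:r3}
S_{k,d}\text{ contains a positive polynomial}\ \Longrightarrow\ \omega\in S_{k+2,d+1}.
\end{equation}

Since $\mathsf B\omega=\omega$, the first assertion of the lemma is now clear. For the second it suffices to show that $\omega\in S_{k,j+1}$ for some $k\le56-j$. We have $\omega\in S_{1,1}$, and \eqref{eq:r3} applied to $\mathsf A^{d-2}\omega\in S_{d-2,d-1}$ gives $\omega\in S_{d,d}$ for $2\le d\le28$. This settles $j\le27$.

It also shows that, for $d\le28$, the space $S_{d,d}$ contains $1,\omega,\mathsf A\omega,\dots,\mathsf A^{d-1}\omega$, and hence every polynomial of degree at most $d$. Iterating \eqref{eq:r2} on $(1-\omega)^{10}\in S_{10,10}$ and on $(1-\omega)^{12}\in S_{12,12}$ gives $\omega^{25}\in S_{20,25}$ and $\omega^{30}\in S_{24,30}$. Finally, \eqref{eq:r3} applied to $\mathsf A^3\omega^{25}$, $\mathsf A^4\omega^{25}$ and $\omega^{30}$ shows that $\omega$ lies in $S_{25,29}$, $S_{26,30}$ and $S_{26,31}$. This settles $j=28,29,30$.
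\end{proof}

\subsection{Proof of Theorem \ref{thm:counter} and Corollary \ref{cor:nonlinear}}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
By scaling we may take $M=\{|z|\le2\}$. It suffices to find $\A$ and a smooth $u\not\equiv0$, supported over $|z|\le1$, such that $f:=-(X+\A)u$ is independent of $t$. Then $I_{\A,0}f=0$ by (F1), and $f\ne0$ by uniqueness for ordinary differential equations. Multiplying $\A$ by a cut-off function makes its support compact in the interior.

\medskip
\noindent{\bf Proof of $(i)$.} With the functions of Proposition \ref{prop:plis}$(i)$, put
\[
u^1:=\sum_{l=0}^6w_lt^{2l+1},\qquad u^2:=\sum_{l=1}^6w_lt^{2l-1},\qquad c:=\sum_{l=0}^6c_lt^{2l}.
\]
Then $t^{-1}u^1-tu^2=w_0$, $Xu^1=\dbar w_0+t^2cw_0$ and $Xu^2=-\partial w_0+cw_0$. Hence $u=(u^1,u^2)$ solves $(X+\A)u=-f$ with
\[
\A=-c\begin{pmatrix}t&-t^3\\t^{-1}&-t\end{pmatrix},\qquad f=\begin{pmatrix}-\dbar w_0\\\partial w_0\end{pmatrix}.
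\]

\noindent{\bf Proof of $(ii)$.} Each operator in Lemma \ref{lem:algebra} lies in some $\F_k$ with $k\ge1$. Unwinding the definition of these spaces produces finitely many $e_1,\dots,e_n\in\Rr$ such that
\[
\mathcal V:=\Rr_0+\mathrm{span}\{t^ie_r:\ 0\le i\le4,\ 1\le r\le n\}
\]
contains all those operators, and $Xe_r\in\mathcal V+\Cm\,t^2\partial^{56}$ for every $r$. We may include $e_1=t$, because $Xt=t^2\partial+\dbar\in\mathcal V$.

Take $w$ from Proposition \ref{prop:plis}$(ii)$ and put $u:=(e_1w,\dots,e_nw)\not\equiv0$. The equation for $w$, multiplied by $t^2$, shows that $t^2\partial^{56}w$ lies in the $C^\infty(M)$-span of $\mathcal Vw$. So does every component of $Xu$. An element of this span is a function of $\x$ plus a combination of the $t^ie_rw$, $0\le i\le4$, with coefficients in $C^\infty(M)$. Thus $Xu=-f-\A u$, with $f$ independent of $t$ and $\A$ of degree at most four. The degree is exactly four by Theorem \ref{thm:three}. Larger ranks are obtained by adding zero blocks.
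\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonlinear}]
We use the pseudo-linearization of \cite{PSU12}. Let $\A^i:=\A+\Phi^i$, $i=1,2$, have the same scattering data. Then $Z:=U_{\A^1}U_{\A^2}^{-1}-\mathrm{id}$ vanishes on $\partial(SM)$ and solves $XZ+\A^1Z-Z\A^2=-(\Phi^1-\Phi^2)$. Theorem \ref{thm:three}, in rank $n^2$, gives $\Phi^1=\Phi^2$.

Now let $\A,f,u$ be as in the proof of Theorem \ref{thm:counter}$(ii)$. For $\epsilon\in\{0,1\}$, the attenuation $\left(\begin{smallmatrix}\A&\epsilon f\\0&0\end{smallmatrix}\right)$ has fundamental solution $\left(\begin{smallmatrix}U_\A&\epsilon u\\0&1\end{smallmatrix}\right)$. Its scattering data do not depend on $\epsilon$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:weight}}\label{app:weight}

We first show that, for every disk $B$ of radius $r\le\sigma^{-\varepsilon}$ and every $s>0$,
\begin{equation}\label{eq:level}
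|\{\y\in B:\ell_0(\y)<s\}|\le Crs .
\end{equation}
We may assume $s\le r$. Fix an integer $d>N/\varepsilon$, and let $p$ be the Taylor polynomial of degree $d$ of one of the $b_j$ at the centre of $B$. On the doubled disk, $b_j-p$ is $o(\sigma^{-N})$ in $C^1$.

Let $K$ be a large constant and $e$ a unit vector. On a line parallel to $e$, the polynomial $p$ either vanishes identically or has at most $d$ complex roots. At points of the line at distance at least $Ks$ from these roots,
\[
|\partial_e^kp|\le\Big(\frac d{Ks}\Big)^k|p|,\qquad1\le k\le d .
\]
By Fubini's theorem, these inequalities hold in $B$ outside a set of area $CKrs$, simultaneously for $d+1$ fixed, pairwise non-parallel vectors $e$. For $k\le d$ the corresponding operators $\partial_e^k$ span all derivatives of order $k$. At a point $\y$ outside the exceptional set, Taylor's formula therefore gives
\[
s\sup_{B(\y,s)}|\nabla p|\le CK^{-1}|p(\y)|\le\tfrac14|p(\y)|,
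\]
once $K$ is large in terms of $d$. Hence $2s\sup|\nabla p|\le\inf|p|$ on $B(\y,s)$. Doing this for each $j$ shows that $B(\y,s)$ is regular for $\y$ outside a set of area $Crs$. This is \eqref{eq:level}.

Since $\sigma^{-1}\le\ell\le1$, it follows that
\[
\int_B\ell^{-1}=|B|+\int_{1/\sigma}^1|B\cap\{\ell<s\}|\,\frac{ds}{s^2}\le Cr\log\sigma .
\]
A disk of radius $r\in[\sigma^{-\varepsilon},8]$ is covered by $C(r\sigma^\varepsilon)^2$ disks of radius $\sigma^{-\varepsilon}$. Thus
\begin{equation}\label{eq:mass}
\int_{B(\x,r)}\ell^{-1}\le Cr\sigma^\varepsilon\log\sigma,\qquad0<r\le8 .
\end{equation}

For $\x\in M$ define
\[
\phi_0(\x):=\int_{|\y|<3}\log\big(|\x-\y|^2+\ell(\y)^2\big)\frac{d\y}{\ell(\y)} .
\]
The Laplacian in $\x$ of the logarithm is $4\ell(\y)^2(|\x-\y|^2+\ell(\y)^2)^{-2}>0$. Keeping only the region $|\y-\x|<\ell(\x)/2$, where $\ell(\y)$ is comparable to $\ell(\x)$, we get $\Delta\phi_0\ge c/\ell$.

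Since $|\x-\y|+\ell(\y)\ge\ell(\x)$, the derivatives of order $k\ge1$ of the logarithm are at most $C_k\max(|\x-\y|,\ell(\x))^{-k}$. Summing \eqref{eq:mass} over the radii $r=2^i\ell(\x)\le8$, $i\ge0$, gives
\[
|\nabla\phi_0|+\ell|\nabla^2\phi_0|\le C\sigma^\varepsilon\log^2\sigma .
\]
The function $\phi:=c^{-1}\sigma^{1+\varepsilon}\phi_0$ has the required properties for large $\sigma$. \qed

\section{Proof of Lemma \ref{lem:glue}}\label{app:glue}

\noindent{\bf The sequence of modes.} Fix a small $\eta>0$, and then a small $h_1>0$ with $\nu(h_1)\in\mathbb N$. Choose recursively
\[
h_{j+1}=h_j-\eta h_j^a+O(h_j^{2a+1})\qquad\text{with}\qquad\nu(h_{j+1})\in\mathbb N .
\]
Then $h_j\downarrow0$. The variables $s_j:=(y-h_j)/h_j^a$ satisfy $s_{j+1}=s_j+\eta+O(h_j)$ on bounded sets. Put $y_j:=(h_j+h_{j+1})/2$.

Let $Y^j$ be a positive multiple of $E\beta|_{h=h_j}$, and write its zeroth component as $e^{i\nu(h_j)\vartheta+\psi_j(y)}$. We choose the multiples so that $\psi_j(y_j)=\psi_{j+1}(y_j)$. For $|s_j|\le2\eta$ we have $\psi_j'=\rho(h_j)+h_j^{-a-1}S'(s_j)+O(h_j^{-a})$. Since $S''(0)=-2a$, this gives
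\begin{equation}\label{eq:cross}
\psi_j'-\psi_{j+1}'=h_j^{-a-1}\big(-a\eta+2a\eta+O(\eta^2)+O(h_j)\big)\ge\eta h_j^{-a-1}.
\end{equation}
Define $\psi:=\max(\psi_j,\psi_{j+1})$ on $[h_{j+1},h_j]$. By \eqref{eq:cross}, $\psi=\psi_j$ on $[y_j,y_{j-1}]$. So $\psi$ is continuous and $\psi'$ is comparable to $y^{-2a}$, whence $e^\psi=O(y^\infty)$ as $y\downarrow0$. By hypothesis, $LY^j=O(h_j^\infty e^{\psi_j})$ together with all derivatives.

\medskip
\noindent{\bf Exact solutions near the crossings.} On functions of frequency $\nu(h_j)$ in $\vartheta$, the operator $L$ is a system of ordinary differential operators. Let $i\in\{j-1,j\}$, $i\ge1$, and use the variable $\varsigma:=(y-y_i)/h_i^{2a}\in[-2,2]$. In this variable $h_i^{2am}L$ has a constant invertible leading coefficient. Its other coefficients are bounded with all derivatives, uniformly in $j$, and $\psi_j$ varies by $O(1)$.

The solution of $LZ=-LY^j$ with the same frequency and zero Cauchy data at $\varsigma=0$ is therefore $O(h_j^\infty e^{\psi_j})$, with all derivatives. We add to $Y^j$ the product of $Z$ with a cut-off function of $\varsigma$ equal to $1$ on $[-1,1]$. This preserves the bound on $LY^j$ and achieves $LY^j=0$ for $|y-y_i|\le h_i^{2a}$.

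\medskip
\noindent{\bf Summation.} Take $\chi\in C_c^\infty((-\frac34,\frac34))$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac23,\frac23]$. Put $y_*:=h_1$ and
\[
Y:=\sum_j\chi(s_j/\eta)\,Y^j .
\]
On $[h_{j+1},h_j]$ only the terms $j$ and $j+1$ are present. Every derivative of $Y$ is $O(y^{-C}e^\psi)$ for some $C$, so $Y$ extends smoothly by zero to $y\le0$.

On the support of $\chi'(s_j/\eta)$ we have $\psi_j\le\psi-c/h_j$, by \eqref{eq:cross}. Hence $LY=O(y^\infty e^\psi)$ with all derivatives. Moreover $LY=0$ for $|y-y_j|\le h_j^{2a}$. At the points of $[h_{j+1},h_j]$ where $|y-y_j|\ge h_j^{2a}/2$, \eqref{eq:cross} gives $|\psi_j-\psi_{j+1}|\ge ch_j^{a-1}$. The larger of the two terms has cut-off equal to $1$, so $|Y_0|\ge cy^{a-1}e^\psi$ there.

Thus $k:=LY/Y_0$, taken to be zero near each $y_j$, is smooth for $y>0$, and all its derivatives are $O(y^\infty)$. It extends smoothly by zero to $y\le0$. Near $y_*$ we have $Y=Y^1$, whose zeroth component has no zeros and has winding number $\nu(h_1)>0$. \qed

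\end{document}
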